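\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Kb}{\bar K}
\newcommand{\sN}{{}^*\mathbb N}
\newcommand{\hh}{\hat h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cM}{\mathcal M}
\newcommand{\scrG}{\mathscr G}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sch}{Sch}

\begin{document}
\title[Zilber-Pink for Transcendental Split Maps]{The Dynamical Zilber-Pink Conjecture for Transcendental Split Maps}
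\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_n$ be complex rational functions of a common degree $d\geq 2$, none of which is a Latt\`es map or is conjugate to a map with algebraic coefficients. We prove the Zilber-Pink conjecture for the self-map $(f_1,\ldots,f_n)$ of $(\bP^1)^n$ in every dimension: if a subvariety $X$ lies in no proper preperiodic subvariety, then its intersections with the preperiodic subvarieties of codimension greater than $\dim X$ are not Zariski dense in $X$. For non-isotrivial maps over a function field, we also prove the dynamical analogue of Habegger's bounded height theorem for preperiodic subvarieties. The main new ingredient is an algebraic independence theorem for the Taylor coefficients of high iterates.
\end{abstract}
\maketitle

\section{Introduction}

Let $f_1,\ldots,f_n$ be rational functions of a common degree $d\geq 2$ in characteristic $0$, and let $\varphi=(f_1,\ldots,f_n)$ act on $(\bP^1)^n$. The $\varphi$-preperiodic subvarieties are the dynamical counterpart of torsion cosets in an algebraic group. Following Medvedev and Scanlon \cite{MeS}, a map is called disintegrated if it is not a Latt\`es map and is not conjugate to a power map or to plus or minus a Chebyshev polynomial. For disintegrated polynomials, Nguyen \cite{Ng} began the study of how a fixed subvariety $X$ meets the union of all periodic, or all preperiodic, subvarieties of a given codimension. By analogy with tori, one expects these intersections to be non-dense when the codimension exceeds $\dim X$, and to have bounded height when it equals $\dim X$. We prove both statements, in all dimensions, for maps with a transcendental modulus.

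Our first result is the dynamical Zilber-Pink conjecture for such maps:

\begin{theorem}\label{ZP}
Let $f_1,\ldots,f_n\in\C(z)$ have degree $d\geq 2$. Assume that no $f_i$ is a Latt\`es map and that no $f_i$ is conjugate to an element of $\bar\Q(z)$. Let $X$ be an irreducible subvariety of $(\bP^1_\C)^n$ lying in no proper $\varphi$-preperiodic subvariety. Then
$$\bigcup_V (X\cap V)$$
is not Zariski dense in $X$, where $V$ runs through the $\varphi$-preperiodic subvarieties of codimension greater than $\dim X$.
\end{theorem}

For example, the theorem applies to $f_i=z^2+c$ for every transcendental $c$. There is no non-degeneracy condition on $X$ and no condition on its field of definition.

When $X$ is a hypersurface, the statement is the dynamical Manin-Mumford theorem of Ghioca, Nguyen and Ye \cite{GNY}, which has recently been made uniform in \cite{DM} and \cite{JY}. For disintegrated polynomials over $\bar\Q$, Ghioca and Nguyen \cite{GN2} prove a version for \emph{periodic} subvarieties when $\dim X\leq 1$ or $\codim X\leq 2$. We know of no disintegrated map for which the conjecture had been established in all dimensions. The closest analogue for algebraic groups is the theorem of Barroero and Dill \cite{BD}, which gives the Zilber-Pink conjecture for complex abelian varieties with trivial $\bar\Q$-trace; see also \cite{CGMM} for tori. A proof for abelian varieties over $\bar\Q$ is announced in \cite{OAI}.

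Our second result concerns heights. A subvariety of $(\bP^1)^n$ is \emph{weakly special} if, up to the order of the factors, it is the product of a point and a preperiodic subvariety (either may involve no factors). An irreducible $Y\subseteq X$ of positive dimension is \emph{anomalous} if it lies in a weakly special $V$ with $\dim Y>\dim X-\codim V$. Let $X^{oa}$ be the complement in $X$ of all anomalous subvarieties.

\begin{theorem}\label{BH}
Let $K$ be the function field of a curve over an algebraically closed field of characteristic $0$. Let $f_1,\ldots,f_n\in\Kb(z)$ have degree $d\geq2$, and assume that none of them is isotrivial or a Latt\`es map. Let $X$ be an irreducible subvariety of $(\bP^1_{\Kb})^n$. Then the Weil height is bounded on
$$\bigcup_V \bigl(X^{oa}(\Kb)\cap V(\Kb)\bigr),$$
where $V$ runs through the $\varphi$-preperiodic subvarieties of codimension at least $\dim X$.
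\end{theorem}

This is the analogue of the theorems of Bombieri, Masser and Zannier \cite{BMZ} and of Habegger \cite{Ha} for tori. For polynomials and periodic $V$, the dynamical statement is due to Nguyen \cite{Ng} for curves and to Ghioca and Nguyen \cite{GN1} in general. Nguyen asks whether his theorem survives when $V$ is only preperiodic \cite[Question 4.6(b)]{Ng}, and notes that the question also makes sense over function fields. The case $\dim X=1$ of Theorem \ref{BH} answers it for non-isotrivial maps. Our method uses a derivation of the ground field, and it does not settle the question over number fields.

We also obtain a Mordell-Lang theorem for grand orbits, of the kind conjectured by Schmidt \cite{Sc}. The grand orbit of $\alpha$ under $f$ is the set of $x$ such that $f^a(x)=f^b(\alpha)$ for some $a,b\geq 0$.

\begin{corollary}\label{ML}
Let $f_1,\ldots,f_n$ be as in Theorem \ref{ZP}. Let $\Gamma_i$ be the union of the preperiodic points of $f_i$ and finitely many grand orbits of $f_i$. Then the Zariski closure of any subset of $\Gamma_1\times\cdots\times\Gamma_n$ is a finite union of weakly special subvarieties.
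\end{corollary}

All three results follow from two inequalities for transcendence degrees (Theorem \ref{main}). The idea is as follows. A point satisfying too many orbit relations can be moved along a formal arc in the direction of the transcendental parameter. This produces arbitrarily many algebraic relations among the Taylor coefficients of the iterates involved. Theorem \ref{jets} says that there can only be boundedly many. Indeed, going back $J$ steps along the orbits divides the heights of these coefficients by $d^J$, while many relations can be combined into one of degree $o(d^J)$. The gradients of such relations have negligible height, and they cut out a Lie algebra of formal vector fields. A wandering critical point then excludes every proper subalgebra.

The combination of derivations with a compactness argument goes back to Ax \cite{Ax} and Zilber \cite{Zi}. Heights on ultrapowers are used as in the theory of globally valued fields \cite{GVF}. Our use of Lie's classification is modelled on the study of the Malgrange groupoid of a rational map by Casale \cite{Ca}. The bookkeeping of degrees rests on the converse to B\'ezout's inequality of Chardin and Philippon \cite{CP} and Walsh \cite{Wa}.

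Section \ref{prep} collects what we need about preperiodic subvarieties. Section \ref{unlikely} states the two inequalities and deduces the results above. Section \ref{secjets} proves the independence theorem, and Section \ref{secdeg} proves the inequalities.

We use the following conventions. Subvarieties and curves are irreducible. A curve in $(\bP^1)^m$ is \emph{non-vertical} if it dominates each factor. From now on $k$ is a countable algebraically closed field, $K=k(t)$, and $\Kb\subset\C$. The height $h(x)$ of $x\in\Kb$ is the degree of $x$ divided by the degree of $t$, both viewed as functions on a curve over $k$. The letters $f,g,f_i$ denote maps of degree $d$ over $\Kb$ that are neither isotrivial nor Latt\`es; such maps are disintegrated. After conjugation we assume that \emph{they all fix $\infty$}. The canonical height of $f$ is $\hh_f=h+O(1)$. We reduce our theorems to this setting in Subsection \ref{deduce}.

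\section{Preperiodic Subvarieties}\label{prep}

The following theorem was deduced from \cite{MeS} by Bell, Ghioca and Tucker for periodic subvarieties; see \cite[Lemma 4.1]{Pa2}. The preperiodic case follows by taking preimages.

\begin{theorem}\label{product}
Up to the order of the factors, a $\varphi$-preperiodic subvariety of dimension $\kappa$ is the product of a preperiodic point and $\kappa$ non-vertical preperiodic curves.
\end{theorem}

The curves that occur come from a finite list:

\begin{proposition}\label{finite}
There is a finite set $\scrG(f,g)$ of non-vertical $(f,g)$-periodic curves such that every non-vertical $(f,g)$-preperiodic curve in $(\bP^1_\C)^2$ is mapped onto a member of $\scrG(f,g)$ by $(f^a,g^b)$ for some $a,b\geq0$.
\end{proposition}

\begin{proof}
It suffices to treat periodic curves $C$, and we may assume that one exists. By \cite[Section 3]{Pa2}, there are $r\geq 1$, a disintegrated map $R$, and maps $A_1,A_2$ with $f^r\circ A_1=A_1\circ R$ and $g^r\circ A_2=A_2\circ R$, such that every $C$ is parametrized by $(A_1\circ U_1,A_2\circ U_2)$ with $U_1,U_2$ commuting with an iterate of $R$. By a theorem of Beaumont (see \cite[Section 2.3]{Pa2}), we can replace $R$ by a fixed iterate so that all such $U_i$ commute with $R$. By \cite[Theorem 1.2]{Pa1}, we then have $U_i=R^{l_i}\circ U_i'$, where $U_i'$ lies in a finite set of maps commuting with $R$. The curve parametrized by $(A_1\circ U_1',A_2\circ U_2')$ is $(f^r,g^r)$-invariant, and it is the image of $C$ under $(f^{rl_2},g^{rl_1})$.
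\end{proof}

In particular there are only countably many preperiodic subvarieties. They are permuted by $\mathrm{Aut}(\C/\Kb)$, so they are all defined over $\Kb$. We record two elementary facts. First, each component of a fiber product over $\bP^1$ of non-vertical preperiodic curves is a non-vertical preperiodic curve, because its iterates are components of finitely many such fiber products. Second, for each non-vertical $(f,g)$-preperiodic curve $C$ there is $\lambda>0$ with
\begin{equation}\label{prop-heights}
\hh_g(y)=\lambda\,\hh_f(x)\quad\text{for all }(x,y)\in C(\Kb).
\end{equation}
Indeed, we may assume that $C$ is periodic, and then both heights are multiples of $\hh_R$ in the parametrization above.

By a theorem of Baker \cite{Ba}, a point of $\bP^1(\Kb)$ has $\hh_f=0$ only if it is preperiodic. We also need the geometric Bogomolov theorem of Mavraki and Schmidt \cite[Theorem 4.1]{MaS}, in the following form.

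\begin{theorem}\label{bogomolov}
Let $H\subset(\bP^1_{\Kb})^m$ be a hypersurface dominating every product of $m-1$ factors. Assume that, for each $\epsilon>0$, the points with $\sum_i\hh_{f_i}(x_i)<\epsilon$ are Zariski dense in $H$. Then $H$ is preperiodic. In particular $m\leq2$.
\end{theorem}

\begin{proof}
We recall the deduction, since our ground field need not be $\bar\Q$. The case $m=1$ is Baker's theorem. Let $m\geq 2$. By \cite[Theorem 1.1]{MSW}, on a dense open subset of $H$, if the first $m-1$ coordinates have canonical height zero then so does the last. By Baker's theorem, preperiodic points are therefore dense in $H$. So $H$ is preperiodic by the dynamical Manin-Mumford theorem over $\C$ \cite{GNY}. Theorem \ref{product} gives $m\leq 2$.
\end{proof}

Finally, Thurston's rigidity theorem \cite{DH} implies that a postcritically finite map that is not Latt\`es is conjugate to a map over $\bar\Q$. Hence $f$ has a wandering critical point. Taking one that is not a strict forward image of another, we obtain:

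\begin{lemma}\label{critical}
There is a critical point $c$ of $f$ such that $\hh_f(c)>0$ and, for every $m$, the set $f^{-m}(c)$ consists of $d^m$ distinct points.
\end{lemma}

\section{Unlikely Intersections and Transcendence Degrees}\label{unlikely}

\subsection{Motivation and Main Results}
A counterexample to either theorem is a sequence of points, and it is convenient to treat such a sequence as a single point. Fix a non-principal ultrafilter on $\mathbb N$; ``almost all'' refers to it. Let $F$, ${}^*k$, $\sN$ and ${}^*\mathbb R$ be the ultrapowers of $\Kb$, $k$, $\mathbb N$ and $\mathbb R$. An object is \emph{internal} if it is given by a sequence of ordinary objects, and \emph{standard} if the sequence is constant. Curves and integers are standard unless we say otherwise. A non-empty internal subset of $\sN$ has a least element. Hence an internal property of all standard integers holds for all integers up to some infinite one; this is called \emph{overspill}.

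For non-negative $A,B\in{}^*\mathbb R$, write $A\lesssim B$ if $A\leq CB$ for some standard $C$, and $A\asymp B$ if also $B\lesssim A$. Write $A\ll B$ if $A\leq\epsilon B$ for \emph{every} standard $\epsilon>0$. Heights extend to $\bP^1(F)$, with values in ${}^*\mathbb R$.

Each point $x\in\bP^1(F)$ considered below comes with one of the maps $f_i$. We write $\hh(x)$ for its canonical height and $x[j]$ for its $j$-th iterate, where $j\in\sN$. We call $x$ \emph{small} if $\hh(x)\ll1$.

Two points are \emph{tied}, written $x\approx y$, if $(x,y)$ lies on a standard non-vertical preperiodic curve. This is an equivalence relation, and $x\approx x[1]$. If $x\approx y$, then $\hh(x)\asymp\hh(y)$ by (\ref{prop-heights}), and $x[j]\approx y[j]$ for all $j\in\sN$ because the curve has a finite orbit. Write $x\sim y$ if $x[a]\approx y[b]$ for some $a,b\in\sN$. This is also an equivalence relation. By Proposition \ref{finite}, we have $x\sim y$ whenever almost all terms of the sequence $(x,y)$ lie on non-vertical preperiodic curves, which may vary from term to term.

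A tuple of points is \emph{reduced} if no entry is a standard preperiodic point and no two entries are tied.

\begin{theorem}\label{main}
Let $x=(x_1,\ldots,x_m)$ be reduced. Let $\kappa$ be the number of $\sim$-classes among the entries with $\hh>0$.
\begin{itemize}
\item[(a)] We have $\td\bigl(K(x)/K\bigr)\geq m-\kappa$.
\item[(b)] Assume that $m\geq1$ and that every $x_i$ has infinite height. Then for every finite tuple $u$ of elements of $F$ of finite height,
$$\td\bigl(K(u,x)/K(u)\bigr)\geq m-\kappa+1.$$
\end{itemize}
\end{theorem}

\subsection{Proofs of Theorems \ref{ZP} and \ref{BH} and Corollary \ref{ML}}\label{deduce}
The \emph{locus} of a tuple is the smallest subvariety over $\Kb$ containing it. If a tuple of non-standard points falls into $m$ classes under $\approx$, then the locus of each class is a preperiodic curve. So the tuple lies in a preperiodic subvariety of dimension $m$.

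\medskip
\noindent\textit{Proof of Theorem \ref{ZP}}:
For each $i$, some regular function over $\Q$ on the moduli space of maps of degree $d$ takes a transcendental value $j_i$ at $f_i$. All the data are algebraic over a field $\Q(t_1,\ldots,t_s)$ with the $t_l$ algebraically independent. For general $\lambda_l\in\Q$, the derivation $\partial_{t_1}+\sum_{l>1}\lambda_l\partial_{t_l}$ kills no $j_i$. Let $k$ be the algebraic closure of the field generated by the $t_l-\lambda_lt_1$ for $l>1$, and let $t=t_1$. Then $j_i\notin k$, so no $f_i$ is isotrivial, and we are in our standing setting.

Suppose that the union is dense. Since $\Kb$ is countable, there is a sequence $\xi_\nu\in (X\cap V_\nu)(\Kb)$ that eventually leaves every proper subvariety of $X$ over $\Kb$, where $V_\nu$ is preperiodic and $\dim V_\nu<n-\dim X$. It defines a point $\xi\in(\bP^1)^n(F)$ with locus $X$. By the assumption on $X$, the tuple $\xi$ is reduced. The partition of the coordinates given by Theorem \ref{product} is the same for almost all $V_\nu$, so $\kappa<n-\dim X$. Theorem \ref{main}(a) gives $\dim X\geq n-\kappa>\dim X$, a contradiction.\qed

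\medskip
\noindent\textit{Proof of Theorem \ref{BH}}:
Suppose that $\xi_\nu\in X^{oa}\cap V_\nu$ have heights tending to infinity, with $\dim V_\nu\leq n-\dim X$. These data involve only countably many constants, so we may work in our standing setting. Let $\xi$ be the point defined by the sequence, and let $Z\subseteq X$ be its locus. Let $I$ index the coordinates of $\xi$ of finite height. Choose representatives $x_1,\ldots,x_m$ for the $\approx$-classes of the other coordinates. Then $m\geq1$ and $\kappa\leq n-\dim X$. Moreover $Z\subseteq(\bP^1)^I\times V'$, with $V'$ preperiodic of dimension $m$.

Choose $\nu$ with $\xi_\nu\in Z$, and let $Y$ be a component through $\xi_\nu$ of the fiber of $Z\to(\bP^1)^I$. Its dimension is at least that of the generic fiber. So Theorem \ref{main}(b) gives
$$\dim Y\geq m-\kappa+1>\max\{0,\ \dim X-(n-m)\}.$$
But $Y$ lies in the product of a point and $V'$, which has codimension $n-m$. Thus $Y$ is anomalous, contradicting $\xi_\nu\in X^{oa}$.\qed

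\medskip
\noindent\textit{Proof of Corollary \ref{ML}}:
Let $X$ be a component of the closure. Choose a base point in each of the given grand orbits that is not preperiodic. As in the proof of Theorem \ref{ZP}, arrange that these points are defined over $\Kb$, and take a sequence in $X\cap\prod\Gamma_i$ defining a point $\xi$ with locus $X$. Suppose the non-standard coordinates of $\xi$ form $m$ classes under $\approx$, and the base points form $m'$ classes. Representatives of all these classes form a reduced tuple with $\kappa\leq m'$. Hence $\dim X\geq m$ by Theorem \ref{main}(a). Since $X$ lies in a weakly special subvariety of dimension $m$, it equals that subvariety.\qed

\begin{remark}
By induction on dimension, for an arbitrary $X$ the union in Theorem \ref{ZP} lies in finitely many proper preperiodic subvarieties. These also contain every component $A$ of an intersection $X\cap V$, with $V$ preperiodic, such that $\dim A>\dim X-\codim V$. To see this, give preperiodic values to $\dim A$ coordinates that are independent on $A$. This is Zilber's form of the conjecture.
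\end{remark}

\section{The Taylor Coefficients of High Iterates}\label{secjets}

\subsection{The Statement}
Throughout this section, fix an infinite positive $N\in{}^*\mathbb R$. For $y\in F$, let $\|y\|\in[0,\infty]$ be the standard part of $h(y)/N$. Put
$$S=\{y\in F:\ \|y\|=0\}.$$
This is an algebraically closed field containing $\Kb$ and ${}^*k$.

Let $f_\tau$ be obtained from $f$ by applying the Taylor expansion $\Kb\to\Kb[[\tau]]$, $t\mapsto t+\tau$, to its coefficients. Put $\dot f=\partial_\tau f_\tau|_{\tau=0}$. The \emph{$r$-jet} of a power series is the tuple of its coefficients of total order at most $r$.

\begin{definition}
A \emph{tower} for $f$ is a sequence $(G_J)_{J\geq0}$ in $F[[\tau,z]]$ with the following properties, where $w_J=G_J(0,0)$ and $u_J=\partial_zG_J(0,0)$:
\begin{itemize}
\item[(i)] $G_J=f_\tau(G_{J+1})$, $u_J\neq0$, and $w_J\notin S$;
\item[(ii)] for each $r$ there is a real $C_r$ such that, for all $J$, every entry $y$ of the $r$-jet of $G_J$ has $\|y\|\leq C_rd^{-J}$.
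\end{itemize}
Towers for $f$ and $g$, with constant terms $w_J$ and $w_J'$, are \emph{linked} if for every $J$ the point $(w_J,w_J')$ lies on an $(f,g)$-periodic curve defined over $\Kb$.
\end{definition}

Note that $\|w_J\|=d^{-J}\|w_0\|>0$. The example to keep in mind is $G_J=f_\tau^{j-J}(x+z)$ with $j$ infinite.

\begin{theorem}\label{jets}
Let $(G_{\alpha,J})_J$, for $1\leq\alpha\leq a$, be towers, no two of which are linked. Then for every $r$, the $r$-jets of $G_{1,0},\ldots,G_{a,0}$ generate over $S$ a field of transcendence degree at least
$$a\binom{r+2}{2}-2a.$$
\end{theorem}

\subsection{Some Preliminary Results}

\begin{lemma}\label{degheight}
Let $L\subset F$ be a function field in one variable over $S$, and let $w\in L$ satisfy $0<\|w\|<\infty$. Then $\deg y/\deg w=\|y\|/\|w\|$ for all $y\in L$, where degrees are taken on the smooth projective curve of $L$.
\end{lemma}

\begin{proof}
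If $p,q$ are positive integers with $p\deg w>q\deg y$, then $p(w)_\infty-q(y)_\infty$ is ample. Weil's height machine bounds $qh(y)-ph(w)$ from above. The bound comes from finitely many polynomial identities over $S$, and it is at most a standard multiple of the sum of the heights of their coefficients. Hence $q\|y\|\leq p\|w\|$. The opposite case is symmetric.
\end{proof}

Let $W=S[[z]]\partial_z$ be the Lie algebra of formal vector fields, with the $z$-adic topology. Let $W_0$ consist of the fields vanishing at $0$. Spaces of power series are linearly compact, so continuous linear maps between them send closed subspaces to closed subspaces. The following facts are classical.

\begin{lemma}\label{lie}
\begin{itemize}
\item[(a)] A proper closed subalgebra of $W$ that is not contained in $W_0$ lies, after a change of coordinate fixing $0$, in the span of $\partial_z,z\partial_z,z^2\partial_z$.
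\item[(b)] $W$ is simple, its continuous automorphisms preserve $W_0$, and its continuous derivations are inner.
\end{itemize}
\end{lemma}

\begin{proof}
A field outside $W_0$ equals $\partial_z$ in a suitable coordinate. An infinite-dimensional subalgebra containing $\partial_z$ has elements of every order, so it is dense. In finite dimension, (a) is Lie's classification of transitive algebras of vector fields on the line.

A non-zero ideal is stable under $\mathrm{ad}\,\partial_z$, so it contains a field outside $W_0$, and the adjoint action of such a field is surjective. By (a), $W_0$ is the only closed subalgebra of codimension one. Finally, after subtracting an inner derivation, a derivation kills $\partial_z$ and $z\partial_z$. Taking brackets with these two fields shows inductively that it kills every $z^m\partial_z$.
\end{proof}

\subsection{Proof of Theorem \ref{jets}}
Write $\mathbf G_J=(G_{1,J},\ldots,G_{a,J})$, and let $\fL=(S[[\tau,z]]\partial_z)^a$. We identify a vector field with its coefficient. We construct a subalgebra $\fg\subseteq\fL$ in Step 1, prove that $\fg=\fL$ in Steps 2--4, and conclude in Step 5.

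\medskip
\textbf{Step 1:} the Lie algebra.
Let $D$ be an $S$-derivation of $F$, acting on series coefficientwise. Since $f_\tau$ has coefficients in $S[[\tau]]$, the chain rule shows that
\begin{equation}\label{etaD}
DG_{\alpha,J}=\eta^D_\alpha\,\partial_zG_{\alpha,J},
\end{equation}
where $\eta^D\in F[[\tau,z]]^a$ does not depend on $J$.

Let $\mathcal P_r$ be the polynomial ring over $S$ in the $r$-jets of $a$ indeterminate series $Y_\alpha$. For $\eta\in\fL$, the rule $Y_\alpha\mapsto\eta_\alpha\partial_zY_\alpha$ defines a derivation $\hat\eta\colon\mathcal P_r\to\mathcal P_{r+1}$ that does not increase degrees. The commutator of $\hat\eta$ and $\hat\eta'$ is, up to sign, the derivation attached to $[\eta,\eta']$. For $Q\in\mathcal P_r$ with $Q(\mathbf G_J)=0$, put
$$\ell_{Q,J}(\eta)=(\hat\eta Q)(\mathbf G_J).$$
This is a linear form over $F$ in the $r$-jet of $\eta$. It kills every $\eta^D$, by (\ref{etaD}).

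For real $\epsilon>0$, let $\cM_r(\epsilon)$ be the $F$-span of the forms $\ell_{Q,J}$ with $J\geq 0$, $Q\in\mathcal P_r$, $Q(\mathbf G_J)=0$ and $\deg Q\leq\epsilon d^J$. These finite-dimensional spaces shrink with $\epsilon$, so they equal a fixed space $\cM_r$ for all small $\epsilon$. Each coefficient of such a form is the value at $\mathbf G_J$ of an element of $\mathcal P_{r+1}$ of degree at most $\epsilon d^J$. By (ii), it has $\|\cdot\|=O_r(\epsilon)$. The entries of the reduced echelon basis of $\cM_r$ are ratios of minors formed from such coefficients. They therefore have $\|\cdot\|=O_r(\epsilon)$ for every small $\epsilon$. Thus \emph{$\cM_r$ is defined over $S$}.

Let $\fg\subseteq\fL$ be the closed subspace annihilated by all the $\cM_r$. By duality:
\begin{itemize}
\item[$(*)$] every $S$-linear relation among finitely many Taylor coefficients that holds on $\fg$ also holds for every $\eta^D$.
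\end{itemize}
We claim that $\fg$ is a Lie algebra. Let $\eta,\eta'\in\fg$. Take $\epsilon$ so small that $\cM_r(\epsilon)=\cM_r$ and $\cM_{r+1}(\epsilon)=\cM_{r+1}$, and let $\ell_{Q,J}$ be one of the generators of $\cM_r(\epsilon)$. Then $\hat\eta Q\in\mathcal P_{r+1}$ vanishes at $\mathbf G_J$ and has degree at most $\epsilon d^J$. Hence $\hat\eta'\hat\eta Q$ vanishes at $\mathbf G_J$. By symmetry so does $\hat\eta\hat\eta'Q$. Thus $\ell_{Q,J}([\eta,\eta'])=0$, which proves the claim.

Let $\fg_0\subseteq W^a$ be the reduction of $\fg$ modulo $\tau$. We will repeatedly use that an element of $F$ is algebraic over $S(w)$ if it is killed by every $D$ that kills $w$.

\medskip
\textbf{Step 2:} $\fg_0$ maps onto each factor $W$.
Fix $\alpha$ and drop it from the notation. If the image were contained in $W_0$, then $(*)$ would give $Dw_0=0$ for all $D$, contradicting $w_0\notin S$. Suppose that the image is proper. Make the change of coordinate of Lemma \ref{lie}(a); it turns our tower into another tower. By $(*)$, we now have $\partial_z^3\eta^D(0,0)=0$ for all $D$.

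Set $\tau=0$, let $\Sch$ denote the Schwarzian derivative, and put
$$R_J=\Sch(G_J)(0)/u_J^2.$$
Writing $\eta=\eta^D$, we have
$$D\Sch(G_J)=\eta'''+2\Sch(G_J)\eta'+\Sch(G_J)'\eta.$$
If $Dw_J=0$, then $\eta(0)=0$ and $Du_J=u_J\eta'(0)$, so $DR_J=0$. Hence $L_J=S(w_J,R_J)$ is a finite extension of $S(w_J)$. The chain rule gives
\begin{equation}\label{schw}
R_J=R_0\cdot(f^J)'(w_J)^2-\Sch(f^J)(w_J).
\end{equation}
So $L_J=L_0(w_J)$, and $[L_J:S(w_J)]\leq[L_0:S(w_0)]$. By (ii), $\|R_J\|=O(\|w_J\|)$. Lemma \ref{degheight} now shows that $\deg R_J$ is bounded independently of $J$.

Let $c$ be as in Lemma \ref{critical}. Choose $i\geq1$ such that $R_0$ has no pole where $w_0=f^i(c)$. For $J\geq i$, each of the $d^{J-i}$ points of $f^{-(J-i)}(c)$ is a critical point of $f^J$, hence a pole of $\Sch(f^J)$. By (\ref{schw}), $R_J$ has a pole above each of them. This is a contradiction for large $J$.

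\medskip
\textbf{Step 3:} $\fg_0=W^a$.
It suffices to show that $\fg_0$ maps onto every product of two factors. Indeed, fix $\alpha$, and for each $\beta\neq\alpha$ take an element of $\fg_0$ with $\beta$-component zero and any prescribed $\alpha$-component. An iterated bracket of suitable such elements is non-zero and supported at $\alpha$. So $\fg_0$ meets the factor $\alpha$ in a non-zero ideal, and therefore contains it.

Suppose that $\fg_0$ does not map onto the product of the factors $\alpha\neq\beta$. Denote the data of these two towers by $f,w_J,u_J$ and $g,w_J',u_J'$. By Step 2 and Goursat's lemma, the image is the graph of a continuous automorphism of $W$. This automorphism preserves $W_0$. So there is $s\in S^\times$ with $\eta_\beta(0,0)=s\,\eta_\alpha(0,0)$ on $\fg$. By $(*)$ and (\ref{etaD}),
$$Dw_J'=s\,(u_J'/u_J)\,Dw_J\quad\text{for all }D.$$
Hence $L_J=S(w_J,w_J')$ has finite degree $A_J$ over $S(w_J)$, and $dw_J'/dw_J=su_J'/u_J$. By (ii) and Lemma \ref{degheight},
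\begin{equation}\label{slope}
\deg(dw_J'/dw_J)\leq CA_J,
\end{equation}
with $C$ independent of $J$. Let $\Gamma\subset(\bP^1_S)^2$ be the curve with generic point $(w_0,w_0')$. It is non-vertical. We will show that it is defined over $\Kb$ and periodic.

\textbf{Step 3.1:} let $c$ be given by Lemma \ref{critical} for $f$. We claim that, for all large $i$, the curve $\Gamma$ contains a point $(f^i(c),b_i)$ with $b_i$ in the forward orbit of a critical point of $g$.

Choose a place $\fp_i$ of $L_i$ at which $w_i=c$. Let $\fp$ be the place of $L_0$ below it, let $e$ be the ramification index of $\fp_i$ over $\fp$, and let $b_i$ be the value of $w_0'$ at $\fp$. The points $f^i(c)$ are distinct. So for large $i$, the value $b_i$ is finite and both $w_0-f^i(c)$ and $w_0'-b_i$ are uniformizers at $\fp$. The local degree $\mu\geq2$ of $f^i$ at $c$ then divides $e$.

Suppose that $b_i$ is not in a critical orbit of $g$. Let $J>i$, and let $\fq$ be a place of $L_J$ above $\fp_i$, with ramification index $e_\fq$. The functions $w_J$ and $w'_J$ are finite at $\fq$. Since $f^{J-i}$ is unramified over $c$, the function $w_J$ has local degree $e_\fq e/\mu$ at $\fq$. Since $g^J$ is unramified over $b_i$, the function $w_J'$ has local degree $e_\fq e$. Thus $dw_J'/dw_J$ vanishes at $\fq$ to order $e_\fq(e-e/\mu)\geq e_\fq$. Summing over $\fq$, we get
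$$\deg(dw_J'/dw_J)\geq[L_J:L_i]=d^{J-i}A_J/A_i.$$
For large $J$ this contradicts (\ref{slope}).

\textbf{Step 3.2:} by Step 3.1, $\Gamma$ has infinitely many $\Kb$-points, so it is defined over $\Kb$. For large $i$, the height $\hh_g(b_i)$ lies between two positive multiples of $\hh_f(f^i(c))=d^i\hh_f(c)$. Hence $b_i=g^{i+l}(c')$, where the integer $l$ and the critical point $c'$ range over finite sets.

We therefore have finitely many orbits $(f^i(c),g^{i+l}(c'))_{i\geq i_0}$ of $(f,g)$, such that at each time $i$ at least one of them lies on $\Gamma$. View them as a single orbit in a power of $(\bP^1)^2$. The Zariski closures of its tails stabilize to a closed set that the product map sends onto itself. Let $Z$ be a component of this set. Then $Z$ is periodic, and one of its projections to $(\bP^1)^2$ lies in $\Gamma$. That projection is periodic, and it is not a point because $c$ is wandering. So it equals $\Gamma$, and $\Gamma$ is periodic.

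The same argument applies after discarding any number of initial terms of the towers. Hence the two towers are linked, contrary to our assumption.

\medskip
\textbf{Step 4:} $\fg=\fL$.
For $j\geq1$, let $\fg_j=\{\eta\bmod\tau:\ \tau^j\eta\in\fg\}$. By Step 3, this is an ideal of $W^a$, hence a sum of factors. Also $[\fg_1,\fg_j]\subseteq\fg_{j+1}$. If $\fg_1=W^a$, then every $\fg_j$ equals $W^a$, and $\fg=\fL$ because $\fg$ is closed.

Suppose instead that $\fg_1$ omits the factor $\alpha$. For $\eta=\eta^0+\tau\eta^1+\cdots\in\fg$, the field $\eta^1_\alpha$ is then a continuous linear function $\gamma(\eta^0)$, and
$$\gamma([v,v'])=[v_\alpha,\gamma(v')]+[\gamma(v),v'_\alpha]\quad\text{for }v,v'\in W^a.$$
Since $W$ is perfect, $\gamma$ vanishes on the factors $\beta\neq\alpha$. On the factor $\alpha$ it is a derivation. So there is $\vartheta\in W$ with $\eta_\alpha^1+[\vartheta,\eta_\alpha^0]=0$ on $\fg$. By $(*)$, the same holds for every $\eta^D$. In other words, the operator $\nabla=\partial_\tau+\vartheta$ commutes modulo $\tau$ with the vector field $\eta_\alpha^D$.

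Drop $\alpha$ from the notation, and put $R_J=(\nabla G_J)(0,0)$. Then
$$DR_J=\eta^D(0,0)\,(\partial_z\nabla G_J)(0,0),$$
so $L_J=S(w_J,R_J)$ is finite over $S(w_J)$. The chain rule gives
$$R_J=f'(w_{J+1})R_{J+1}+\dot f(w_{J+1}).$$
Hence $L_{J+1}=L_J(w_{J+1})$, the degrees $[L_J:S(w_J)]$ are non-increasing, and $\deg R_J$ is bounded as in Step 2. After discarding initial terms, we may assume that $[L_J:S(w_J)]$ is constant. Write the trace of $R_J$ to $S(w_J)$, divided by this constant, as $\rho_J(w_J)$. The rational functions $\rho_J$ have degree at most $\deg R_J$, and
$$\rho_J\circ f=f'\rho_{J+1}+\dot f.$$

The differences $v_J=\rho_{J+1}-\rho_J$ satisfy $v_0\circ f^J=(f^J)'v_J$. If $v_0\neq0$, choose $i\geq1$ with $v_0(f^i(c))\neq0$. Then $v_J$ has a pole at each of the $d^{J-i}$ points of $f^{-(J-i)}(c)$, which is impossible for large $J$. So $v_0=0$, and $\rho=\rho_0$ satisfies
\begin{equation}\label{trivial}
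\rho\circ f-f'\rho=\dot f.
\end{equation}
View $\rho$ as a rational vector field on $\bP^1$, and (\ref{trivial}) as an identity of sections of $f^*T_{\bP^1}$. The section $\dot f$ is regular. So if $\rho$ has a pole of order $e$ at $f(p)$, then it has a pole of order at least $e\deg_pf$ at $p$. The finite set of poles is thus backward invariant, so $f$ is totally ramified over it, and no pole can have maximal order. Hence $\rho$ is regular.

Now (\ref{trivial}) says that $\dot f$ is tangent to the conjugacy class of $f$. So $d/dt$ kills the coordinates of $f$ in the moduli space, and $f$ is isotrivial. This contradiction shows that $\fg=\fL$. Since $\cM_r$ is defined over $S$, it follows that $\cM_r=0$ for all $r$.

\medskip
\textbf{Step 5:} the count.
Fix $r\geq 1$; the case $r=0$ is trivial. Let $M=a\binom{r+2}{2}$ be the number of variables of $\mathcal P_r$. Let $\varrho$ be the transcendence degree in the theorem, and suppose that $\varrho<M-2a$. Below, implied constants do not depend on $J$ or $B$.

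Invert the relation $G_{\alpha,0}=f_\tau^J(G_{\alpha,J})$ at $w_{\alpha,J}$. This expresses each entry of the $r$-jet of $G_{\alpha,J}$ as a polynomial of degree at most $r$ in the $r$-jet of $G_{\alpha,0}$, whose coefficients are rational functions of $w_{\alpha,J}$ over $\Kb$ of degree $O(d^J)$. The monomials of degree at most $rB$ in the $r$-jet of $\mathbf G_0$ span a space of dimension $O(B^\varrho)$ over $S$. After clearing a common denominator, we see that the monomials of degree at most $B$ in the $r$-jet of $\mathbf G_J$ span a space of dimension
$$O\bigl((Bd^J)^aB^{\varrho}\bigr).$$
There are at least $B^M/M!$ such monomials, and $M-a-\varrho\geq a+1$. So some non-zero $Q\in\mathcal P_r$ of degree $O(d^{Ja/(a+1)})$ vanishes at $\mathbf G_J$.

Take such a $Q$ of least degree. Its gradient at $\mathbf G_J$ is non-zero. Multiplication by the unit $\partial_zG_{\alpha,J}$ is bijective on $r$-jets, so $\ell_{Q,J}\neq0$. Letting $J\to\infty$ shows that $\cM_r(\epsilon)\neq0$ for every $\epsilon$, contradicting Step 4. Theorem \ref{jets} follows.\qed

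\section{The Degrees of the Equations of a Point}\label{secdeg}

\subsection{Some Preliminary Results}
From now on $n$ denotes the length of a tuple $\xi=(\xi_1,\ldots,\xi_n)\in F^n$, and $\xi_0=t$. Fix weights $\omega_0,\ldots,\omega_n\in\sN$ with $1\leq\omega_0\leq\omega_i$.

An \emph{equation} is an internal polynomial $P(X_0,\ldots,X_n)$ over ${}^*k$, of possibly infinite degree, that vanishes at $(t,\xi)$. Its \emph{weight} is its degree when $X_i$ is given degree $\omega_i$. It has a Taylor expansion $P(t+\tau,\xi+Z)\in F[[\tau,Z_1,\ldots,Z_n]]$. Its \emph{gradient} is $(\partial P/\partial X_i(t,\xi))_{1\leq i\leq n}$. Including $i=0$ would not change any linear relation among gradients, as one sees by differentiating $P(t,\xi)=0$ with respect to $t$.

Define the \emph{thresholds} $\delta_1\leq\cdots\leq\delta_n$ as follows: $\delta_i$ is the least $B\in\sN$ such that the gradients of the equations of weight at most $B$ span a space of dimension at least $i$.

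\begin{lemma}\label{formal}
Let $N\geq1$. Let $P_1,\ldots,P_c$ be equations of weight $\lesssim N$ whose gradients form a basis for the span of the gradients of all equations of weight $\lesssim N$. Then the Taylor expansion of every equation of weight $\lesssim N$ lies in the ideal generated by those of $P_1,\ldots,P_c$.
\end{lemma}

\begin{proof}
Choose a $c\times c$ minor $\Delta$ of the Jacobian matrix of $P_1,\ldots,P_c$ that does not vanish at $(t,\xi)$. Call the remaining variables, including $X_0$, free. For each free variable, Cramer's rule gives a derivation that kills the $P_i$ and the other free variables, and sends the chosen variable to $\Delta$. Its coefficients are polynomials of weight $\lesssim N$.

By the assumption on gradients, these derivations send equations of weight $\lesssim N$ to equations of weight $\lesssim N$. So all iterated derivatives of such an equation $P$ vanish at $(t,\xi)$. The ring $F[[\tau,Z]]/(P_1,\ldots,P_c)$ is the power series ring in the free variables, and our derivations act on it as unit multiples of the partial derivatives. Hence the image of $P$ in it is zero.
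\end{proof}

We use the following converse to B\'ezout's inequality \cite[Theorem 1.3]{Wa}: every curve $C\subset\bA^{n+1}$ is a component of the zero set of $n$ polynomials, the product of whose degrees is at most $c(n)\deg C$. It is stated over $\C$, and it holds over $k$ by the Lefschetz principle.

\begin{lemma}\label{prodformula}
With $[K(\xi):K]\in\sN$ denoting the internal degree, we have
$$\delta_1\cdots\delta_n\asymp[K(\xi):K]\ \omega_0\cdots\omega_n\ \max_{0\leq i\leq n}\frac{h(\xi_i)}{\omega_i}.$$
\end{lemma}

\begin{proof}
The constructions below are made for each term of the sequence. We may add a constant to $\xi_0$, and add to each other $\xi_i$ a polynomial in $t$ of degree at most one. This preserves the thresholds, and it changes the maximum by a bounded factor. By a general choice, we can assume that each $\xi_i$ has a simple zero at a place of $K(\xi)$ where the others are units.

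Choose $s_i$ with $s_i^{\omega_i}=\xi_i$, for $0\leq i\leq n$. By Eisenstein's criterion, the monomials $s^e$ with $0\leq e_i<\omega_i$ form a basis of $k(s)$ over $K(\xi)$. Let $C\subset\bA^{n+1}$ be the curve with generic point $s$. Its degree is comparable to the largest degree of a coordinate function, which is the right-hand side of the lemma.

Every polynomial in variables $Y_0,\ldots,Y_n$ can be written uniquely as
$$\sum_eY^eP_e(Y_0^{\omega_0},\ldots,Y_n^{\omega_n}),\qquad 0\leq e_i<\omega_i.$$
It vanishes on $C$ if and only if each $P_e$ is an equation. So the $\delta_i$ are also the thresholds of $s$ with all weights equal to $1$, where $s_0$ plays the role of $t$. B\'ezout's inequality gives $\deg C\leq\delta_1\cdots\delta_n$.

Conversely, let $Q_1,\ldots,Q_n$ be given by the theorem quoted above, in order of increasing degree. Let $\mu$ be the multiplicity along $C$ of the scheme they define. B\'ezout's inequality gives $\mu\deg C\leq\prod\deg Q_i$, so $\mu\leq c(n)$. Thus the Taylor expansions of the $Q_i$ at $s$, taken modulo $\tau$, generate an ideal of finite colength in $F[[Z_1,\ldots,Z_n]]$.

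If $\delta_i\gg\deg Q_i$ for some $i$, apply Lemma \ref{formal} with $N=\deg Q_i$. It places $Q_1,\ldots,Q_i$ in an ideal generated by fewer than $i$ equations. Then all the $Q_j$ lie in a proper ideal with fewer than $n$ generators, which has infinite colength modulo $\tau$. Hence $\delta_i\lesssim\deg Q_i$ for all $i$, and $\delta_1\cdots\delta_n\lesssim\deg C$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\textbf{Step 1:} we arrange the entries of $x$ into trees.
For points with $\hh>0$, write $y\preceq y'$ if $y'\approx y[j]$ for some $j\in\sN$. In that case $\hh(y')\asymp d^j\hh(y)$, and $y\approx y'$ if and only if $j$ is finite. So $\preceq$ is a partial order on $\approx$-classes, and the classes above a given one are totally ordered.

Two points $y\sim y'$ have a least upper bound. To see this, consider the set of $j\in\sN$ such that $(y[j],y'[j'])$ lies on a curve of the finite set $\scrG$ of Proposition \ref{finite} for some $j'\in\sN$. This set is internal and non-empty. Let $j_0$ be its least element. Then $y[j_0]$ is an upper bound. If $y[j]$ is another one, Proposition \ref{finite} gives $j_0\leq j+l$ for some standard $l$, so $y[j_0]\preceq y[j]$.

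Suppose that $\hh(x_i)>0$, and that we adjoin to $x$ an iterate $x_i[j]$ tied to no entry. Then $m$ increases by one, $\kappa$ is unchanged, and the transcendence degrees increase by at most one. The hypotheses are preserved. So it suffices to prove the theorem for the larger tuple. We first enlarge $x$ so that above every small entry with $\hh>0$ there is an entry with $\hh\asymp1$. We then adjoin the least upper bounds of all pairs in the same $\sim$-class. The result is closed under least upper bounds, because the least upper bound of a finite set is that of two of its members.

Each of the $\kappa$ classes now has a largest entry, which is not small. Let $y$ be any other entry that is not small, and let $y^+$ be the least entry strictly above it. We call the pair $(y,y^+)$ an \emph{edge}. We have $y^+\approx y[j]$ with $j$ infinite. If there are $a$ edges and $p$ small entries, then
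\begin{equation}\label{count}
m-\kappa=a+p.
\end{equation}

If an entry that is not small has a critical iterate $y[j]$, then comparing heights shows that $j$ is finite. Such an entry is standard and wandering, and we replace it by a standard iterate whose orbit avoids the critical points. Finally, choose $\theta\in\Kb$ such that $K(\theta)$ is a field of definition for the maps and for the finitely many curves that tie $y[j]$ to $y^+$.

\medskip
\textbf{Step 2:} each edge accounts for a threshold.
Let $\xi\in F^n$ consist of $\theta$, the entries of $x$, and possibly some further elements of finite height. Give $t$ and all coordinates of finite height a common weight $\omega_0$. Give each other coordinate the weight $\lceil h(\xi_i)\rceil$. We take $\omega_0=1$, except that in case (b) we allow any $\omega_0\ll\min h(x_i)$. Let $K'={}^*k(t)$ be the ordinary field generated by ${}^*k$ and $t$.

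A \emph{scale} is the $\asymp$-class of an infinite height $N=h(\xi_i)$. For each scale, let:
\begin{itemize}
\item $n_N$ be the number of coordinates of height $\asymp N$;
\item $b_N$ be their transcendence degree over the field generated by $K'$ and the coordinates of height $\ll N$;
\item $a_N$ be the number of edges with $\hh(y^+)\asymp N$.
\end{itemize}
Then $\sum_Na_N=a$. We claim:
\begin{equation}\label{claim}
\text{at least $m_N:=a_N+n_N-b_N$ of the thresholds are $\asymp N$.}
\end{equation}

\textbf{Step 2.1:} we construct an arc.
Choose a list $\mathbf P$ of equations of weight $\ll N$ whose gradients form a basis for the span of the gradients of all such equations. They involve only coordinates of height $\ll N$. Since $h(\xi_i)\lesssim\omega_i$, their Taylor coefficients lie in the field $S$ of Section \ref{secjets}.

Among the coordinates of height $\asymp N$, choose $b_N$ forming a transcendence basis. The minimal polynomials of the others, with denominators cleared, give a list $\mathbf Q$ of $n_N-b_N$ equations of weight $\lesssim N$. Their Taylor coefficients lie in $S(\xi)$. The gradients of $\mathbf P$ and $\mathbf Q$ together are independent.

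Complete these to a basis for the gradients of the equations of weight $\lesssim N$, using a list $\mathbf R$ of $s$ further equations. The number of thresholds $\asymp N$ is then $n_N-b_N+s$. So we must show that $s\geq a_N$.

Choose a set $I$ of coordinates whose differentials complete the gradients of $\mathbf P,\mathbf Q,\mathbf R$ to a basis of $F^n$. By the formal implicit function theorem, there is $\xi(\tau)\in F[[\tau]]^n$ with $\xi(0)=\xi$, constant in the coordinates $I$, such that $(t+\tau,\xi(\tau))$ satisfies $\mathbf P,\mathbf Q,\mathbf R$. By Lemma \ref{formal}, this arc satisfies \emph{every} equation of weight $\lesssim N$. In particular, $\theta(\tau)$ is the Taylor expansion of $\theta$.

Now apply the implicit function theorem to $\mathbf P$, $\mathbf Q$ and the conditions on $I$ alone. It expresses the $r$-jet of $\xi(\tau)$ over $S(\xi)$ in terms of the $r$-jets of $s$ of its coordinates. So the field $\Omega_r$ generated over $S$ by the $r$-jet of $\xi(\tau)$ satisfies
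\begin{equation}\label{fewparams}
\td(\Omega_r/S)\leq sr+n.
\end{equation}

\textbf{Step 2.2:} we construct towers.
Let $(y,y^+)$ be an edge with $y^+\approx y[j]$ and $\hh(y^+)\asymp N$. Then $d^j(1+h(y))\asymp N$, since $y$ is not small. For standard $J$, put
$$G_J=f_\tau^{j-J}(y+z).$$
The iterate $f^{j-J}$ is a quotient of polynomials in $t$, $\theta$ and its variable, of degree $O(d^{j-J})$. So the entries of the $r$-jet of $G_J$ have height $O_r(Nd^{-J})$. Also $w_J=y[j-J]\notin S$, and $u_J\neq0$ because the orbit of $y$ avoids the critical points. Thus $(G_J)$ is a tower.

Suppose that the towers of two edges $(y,y^+)$ and $(y',y'^+)$ are linked. The periodic curve $C_J$ through $(w_J,w_J')$ is the locus of that point. Hence it is non-vertical, and $C_{J+1}$ maps onto $C_J$. So all the $C_J$ belong to the finite cycle of $C_0$. By overspill, $y[j-J]\approx y'[j'-J]$ for some infinite $J\leq\min(j,j')$. The least upper bound of $y$ and $y'$ is therefore an entry strictly below both $y^+$ and $y'^+$. It must equal both $y$ and $y'$, so the two edges coincide. Thus Theorem \ref{jets} applies to the $a_N$ towers.

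\textbf{Step 2.3:} we compare the two.
Let $\Phi(y[j],y^+)=0$ be the irreducible relation given by the tie, with coefficients in $k[t,\theta]$. Substituting the formula for $f^j$ and clearing denominators gives an equation of weight $\lesssim N$. The arc satisfies it. That is,
$$\Phi_\tau(\gamma(\tau),y^+(\tau))=0,\quad\text{where }\gamma(\tau)=G_0(\tau,y(\tau)-y).$$
The point $(y[j],y^+)$ is generic over $\Kb$ on the non-vertical curve $\Phi=0$, so neither partial derivative of $\Phi$ vanishes there. Hence the $r$-jet of $\gamma$ is algebraic over $\Omega_r$.

For $1\leq l\leq r$, the coefficient of $\tau^l$ in $\gamma$ is the coefficient of $\tau^lz^0$ in $G_0$, plus an $\Omega_r$-linear combination of the coefficients of $\tau^{i}z^{i'}$ in $G_0$ with $i'\geq1$ and $i+i'\leq r$. So for each tower, $r$ entries of the $r$-jet of $G_0$ are algebraic over the field generated by $\Omega_r$ and the other entries. Theorem \ref{jets} and (\ref{fewparams}) give
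$$a_N\binom{r+2}{2}-2a_N\leq a_N\binom{r+2}{2}-a_Nr+sr+n.$$
Letting $r\to\infty$, we get $s\geq a_N$. This proves (\ref{claim}).

\medskip
In the remaining steps we perturb the weights or the tuple by a slowly growing factor $E$. The thresholds found in (\ref{claim}) cannot move, while Lemma \ref{prodformula} forces others to do so. Let $n_1$ be the number of coordinates of $\xi$ of finite height, so that $n=n_1+\sum_Nn_N$. We write $\omega_i$ and $\delta_i$ for the weights and thresholds with $\omega_0=1$. We always take $E\in\sN$ infinite and so small that
\begin{equation}\label{slow}
\text{$E\ll$ every infinite ratio of two of the numbers $1,\ \omega_i,\ \delta_i$.}
\end{equation}

\medskip
\textbf{Step 3:} proof of (b).
Take $\xi=(\theta,u,x)$. Let $\delta_i'$ be the thresholds for $\omega_0=E$, so that $\delta_i\leq\delta_i'\leq E\delta_i$. Some coordinate has infinite height, so the maximum in Lemma \ref{prodformula} is $\asymp1$ for both systems of weights. Therefore
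$$\prod_i\delta_i'/\delta_i\asymp E^{n_1+1}.$$
If $\delta_i'\asymp N$ for a scale $N$, then $\delta_i\asymp N$ by (\ref{slow}). So by (\ref{claim}), at least $\sum m_N$ of the factors are $\asymp1$. The others are at most $E$. Hence
$$n_1+1\leq n-\sum m_N=n_1+\sum b_N-a.$$
Here $a=m-\kappa$ by (\ref{count}), and $\sum b_N\leq\td(K(u,x)/K(u))$. This proves (b).

\medskip
\textbf{Step 4:} proof of (a).
Take $\xi=(\theta,x)$. Let $b_1$ be the transcendence degree over $K'$ of the coordinates of finite height, and put $m_1=n_1-b_1$. Let $Z\subseteq\bA^{1+n_1}$ be the variety over ${}^*k$ whose generic point consists of $t$ and these coordinates. It has dimension $b_1+1$, and we also regard it as an internal variety. The equations of finite weight are exactly the polynomials of standard degree in these variables that vanish on $Z$. So $\delta_i$ is finite if and only if $i\leq m_1$.

Let $x_1,\ldots,x_q$ be a transcendence basis over $K'$ among the small entries. We will show that
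\begin{equation}\label{goal}
q\leq n-m_1-\sum m_N.
\end{equation}
By overspill, we can choose an infinite $j$ such that $E=d^j$ satisfies (\ref{slow}) and also the following:
\begin{itemize}
\item for $i\leq q$, the point $y_i=x_i[j]$ is not $\infty$ and has $\hh(y_i)\leq1$;
\item every equation of weight at most $E^3$ involves only $t$ and the coordinates of finite height, and vanishes on $Z$.
\end{itemize}
Let $\delta_1',\ldots,\delta_{n+q}'$ be the thresholds of $\xi'=(\xi,y_1,\ldots,y_q)$, with $\omega_0=1$. The new coordinates have finite height and weight $1$, and they do not change the internal field $K(\xi)$. So Lemma \ref{prodformula} gives
\begin{equation}\label{sameprod}
\delta_1'\cdots\delta_{n+q}'\asymp\delta_1\cdots\delta_n.
\end{equation}

The relations $y_i=x_i[j]$ give $q$ equations of weight $\lesssim E$, whose gradients are independent modulo those of the equations of $\xi$. In the other direction, substituting for the $y_i$ turns an equation of $\xi'$ into an equation of $\xi$. This multiplies weights by $O(E)$, and it lowers the rank of a family of gradients by at most $q$. Therefore
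\begin{equation}\label{interlace}
\delta'_{m_1+q}\lesssim E,\qquad\text{and}\qquad \delta_i/E\lesssim\delta_{i+q}'\lesssim\delta_i\ \text{ for }i>m_1.
\end{equation}

Take equations of $\xi'$ of weights at most $\delta_1',\ldots,\delta_{m_1+q}'$ with independent gradients. After substituting for the $y_i$, they have weight $\lesssim E^2$, so they vanish on $Z$. Thus they vanish on the closure $Z'\subseteq\bA^{1+n_1+q}$ of the graph of $(x_1[j],\ldots,x_q[j])$ over $Z$. The variety $Z'$ has codimension $m_1+q$, so it is a component of their zero set.

Extend $t,x_1,\ldots,x_q$ to a transcendence basis of coordinate functions on $Z$, and then replace each $x_i$ with $i\leq q$ by $y_i$. The resulting linear projection of $Z'$ is generically finite, of degree at least $E^q$. Hence $\deg Z'\geq E^q$, and B\'ezout's inequality gives
\begin{equation}\label{low}
\delta_1'\cdots\delta_{m_1+q}'\geq E^q\asymp E^q\,\delta_1\cdots\delta_{m_1}.
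\end{equation}

Now apply (\ref{claim}) to $\xi'$. Adjoining the $y_i$ can only decrease $b_N$, so at least $m_N$ of the thresholds of $\xi'$ are $\asymp N$. By (\ref{interlace}) and (\ref{slow}), each of them is a $\delta_{i+q}'$ with $i>m_1$ and $\delta'_{i+q}\asymp\delta_i$. For the remaining $i>m_1$, we have $\delta'_{i+q}\gtrsim\delta_i/E$. Together with (\ref{sameprod}) and (\ref{low}), this gives
$$1\gtrsim E^{\,q-(n-m_1-\sum m_N)},$$
which proves (\ref{goal}).

The right-hand side of (\ref{goal}) equals $b_1+\sum b_N-a=\td(K'(x)/K')-a$. So $x$ has transcendence degree at least $a$ over the field generated by $K'$ and the small entries. The same is then true with $K$ in place of $K'$.

By (\ref{count}), it remains to show that the $p$ small entries are algebraically independent over $K$. If they are not, the locus of a minimal dependent subset satisfies the hypotheses of Theorem \ref{bogomolov}. It is then a preperiodic point or a non-vertical preperiodic curve, which is impossible because $x$ is reduced. This proves (a).\qed

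\subsection{Further Questions}
The transcendental parameter is used in an essential way in Step 2.1 above. The arc constructed there turns a single excess relation into $r$ relations among $r$-jets, for every $r$. An isolated intersection point over $\bar\Q$ admits no such arc, and our argument gives no information about it. So we do not settle the following:

\begin{question}
Do Theorems \ref{ZP} and \ref{BH} hold for disintegrated maps defined over a number field, with the arithmetic Weil height?
\end{question}

\end{document}
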